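\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\sB}{\mathsf B}
\newcommand{\bs}{\mathbf s}
\newcommand{\vare}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\diff}{\,\mathrm d}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Dim}{Dim}

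\title[A short proof of effective Oppenheim]{A short proof of the effective
Oppenheim conjecture with a polynomial error rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Lindenstrauss, Mohammadi, Wang, and Yang
on the values of indefinite ternary quadratic forms. The argument takes place in
the linear space of quadratic forms, and it uses no decoupling, sum-product, or
spectral gap estimates. It rests on two classical results: quantitative
nondivergence and Rogers' second moment formula.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to give an elementary proof of the following.

\begin{thm}\label{thm: main}
There is an absolute constant $\kappa>0$ with the following property. Suppose
that $Q$ is an indefinite ternary quadratic form of determinant $1$, that $R$ is
sufficiently large in terms of $\norm Q$, and that $T\geq R$. Then one or both
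of the following hold.
\begin{enumerate}
\item Given any real $s$ with $|s|\leq R^{\kappa}$, one can find a primitive
$v\in\Z^3$ with $\norm v<T$ and
\[
|Q(v)-s|\leq R^{-\kappa}.
\]
\item Some nondegenerate integral form $Q'$ with $\norm{Q'}\leq R$ satisfies
\[
\norm{Q-\lambda Q'}\leq RT^{-2},\qquad\lambda=(\det Q')^{-1/3}.
\]
\end{enumerate}
\end{thm}

This contains the main theorem of Lindenstrauss, Mohammadi, Wang, and
Yang~\cite[Thm.~1.1]{LMWY23}, where $T\geq R^A$ and the bound in part~(2) is
$R^A(\log T)^AT^{-1}$. It also contains the later version in~\cite{LMWY25},
where that bound is $R^A(\log T)^AT^{-2}$.

\begin{coro}
Suppose also that $Q$ has algebraic coefficients and is not a multiple of an
integral form. If $T$ is large in terms of $Q$, then every $s$ with
$|s|\leq T^{\kappa/2}$ is within $T^{-\kappa/2}$ of $Q(v)$ for some primitive
$v\in\Z^3$ with $\norm v<T$.
\end{coro}

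Indeed, take $R=T^{1/2}$. Part~(2) would place an irrational ratio of two
coefficients of $Q$ within $O(R^{-3})$ of a rational number with denominator at
most $R$, which Roth's theorem forbids.

The Oppenheim conjecture was settled by Margulis~\cite{Mar89}, and for primitive
vectors by Dani and Margulis~\cite{DM89}. Lindenstrauss and
Margulis~\cite{LM14} obtained a logarithmic rate. In~\cite{LMWY23,LMWY25} the
polynomial rate is derived from an equidistribution theorem on
$\SL_3(\R)/\SL_3(\Z)$, following the method of~\cite{LM23,LMW22}. That proof
combines an avoidance principle for periodic orbits, a closing lemma, a
Margulis function, the spectral gap, and the projection theorem of Gan, Guo,
and Wang~\cite{GGW}, which depends on decoupling~\cite{BDG}. The more general
equidistribution theorem of Lin~\cite{Lin} uses Bourgain's discretized
projection theorem~\cite{Bou10} and estimates for Brascamp--Lieb constants in
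place of~\cite{GGW}.

We do not reprove the equidistribution and counting theorems of these papers.
For Theorem~\ref{thm: main} it suffices to know that the forms equivalent to
$Q$ fill out most of the five dimensions available to them.

\begin{thm}\label{thm: many forms}
There is an absolute constant $\theta>0$ with the following property. Let $Q$,
$R$, and $T$ be as in Theorem~\ref{thm: main}, assume that part~(2) fails, and
put $\rho=R^{-\theta}$. Then among the forms
\[
Q\circ\gamma,\qquad\gamma\in\SL_3(\Z),\quad\norm\gamma\leq\rho T,
\]
there are at least $\rho^{-19/4}$ which have norm $O_{\norm Q}(1)$ and are
pairwise more than $\rho$ apart.
\end{thm}

\subsection*{The steps of the proof}
We keep the three phases of~\cite{LM23,LMW22,LMWY23}, which go back
to~\cite{BFLM}. A closing lemma gives a small positive dimension
(\S\ref{sec: initial}), this dimension is increased (\S\ref{sec: improve}), and
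large dimension gives the conclusion (\S\ref{sec: values}). Since we work with
forms rather than lattices, every map to be iterated is linear and one bounded
set of forms serves throughout. A single closing lemma covers all qualities of
rational approximation to $Q$, so no avoidance principle is needed. In the last
phase a second moment bound replaces the spectral gap.

The main simplification is in the estimate which drives the second phase,
Theorem~\ref{thm: projection}. Estimates of this kind, with better exponents,
are deduced from~\cite{GGW} in~\cite{LMWY25} and by Lin and Ohm~\cite{LO}. We
follow the plan of B\'enard and He~\cite{BH24,BH25} and Lin~\cite{Lin}: show by
submodularity that no direction loses dimension, and then find a gain in one
direction. In those works the gain comes from Bourgain's theorem. Our
observation is that here it follows from the no-loss estimate itself and the
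inequality
\begin{equation}\label{eq: transversal}
\bigl|\{r\in[0,1]:|p(r)|\leq a,\ |p'(r)|>b\}\bigr|\leq 8a/b
\qquad(\deg p\leq4).
\end{equation}
To see~\eqref{eq: transversal}, note that a nonconstant $p$ takes each value at
most four times, so $\int_{|p|\leq a}|p'|\leq8a$. Splitting according to the size
of a derivative is an old device, cf.~\cite{Kau,BKM}.

The exponents we obtain are explicit but minute; $\kappa=\exp(-10^8)$ is
admissible.

\section{Notation and preliminary results}\label{sec: prelim}

Let $G=\SL_3(\R)$ and $\Gamma=\SL_3(\Z)$. We identify ternary forms with
elements of the space $\cS\simeq\R^6$ of symmetric matrices, so that
$w\circ g=g^{\mathsf T}wg$. Vectors carry the Euclidean norm and matrices the
operator norm. We write $B(w,\rho)$ for a closed ball in $\cS$, and $|\cdot|$ or
$\Leb$ for Lebesgue measure. Implied constants depend at most on $\norm Q$, as
does the meaning of ``large'' and ``small''.

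Put $Q_0(x)=2x_1x_3-x_2^2$ and $H=\SO(Q_0)$. This group contains
\[
u_r=\begin{pmatrix}1&r&r^2/2\\0&1&r\\0&0&1\end{pmatrix}
\quad\text{and}\quad
d_\delta=\begin{pmatrix}\delta&0&0\\0&1&0\\0&0&\delta^{-1}\end{pmatrix}.
\]
Let $\cQ$ be the set of indefinite forms of determinant $1$. By diagonalizing,
we write each $q\in\cQ$ as $Q_0\circ g_q$, where $g_q\in G$ and
$\norm{g_q^{\pm1}}$ is bounded in terms of $\norm q$.

\subsection*{Two classical results}
The first is the nondivergence theorem of Kleinbock and Margulis, combined with
Mahler's compactness criterion.

\begin{thm}[{\cite[Thm.~5.2]{KM}}]\label{thm: KM}
There is a compact set $\Omega\subset G$ with the following property. Let
$g:\R\to G$ have polynomial entries of degree at most $2$, and suppose
$\max_{r\in[0,1]}\norm{g(r)v}\geq1$ for every nonzero $v$ in $\Z^3$ or in
$\bigwedge^2\Z^3$. Then $|\{r\in[0,1]:g(r)\in\Omega\Gamma\}|\geq3/4$.
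\end{thm}

\begin{thm}[{\cite[Thm.~5]{Rog}}]\label{thm: Rogers}
Let $A\subset\R^3$ be a bounded Borel set with $|A|>0$. With respect to the Haar
probability measure on $G/\Gamma$, the number of primitive vectors of $g\Z^3$ in
$A$ has mean $|A|/\zeta(3)$ and variance at most $2|A|/\zeta(3)$. In particular,
it vanishes with probability at most $2\zeta(3)/|A|$.
\end{thm}

\subsection*{Bounded forms}
Fix $C_0=\norm Q+1+\max_{\omega\in\Omega}\norm\omega^2$, and put
\[
\cK=\{q\in\cQ:\norm q\leq C_0\},\qquad
\cF(L)=\cK\cap\{Q\circ\gamma:\gamma\in\Gamma,\ \norm\gamma\leq L\}.
\]

\begin{lemma}\label{lem: count}
If $q\in\cK$ and $L\geq1$, then there are $O(L)$ elements $\gamma\in\Gamma$ with
$\norm\gamma\leq L$ and $\norm{q\circ\gamma}\leq C_0+1$.
\end{lemma}

\begin{proof}
For such $\gamma$, the element $h=g_q\gamma g_{q\circ\gamma}^{-1}$ belongs to $H$
and has norm $O(L)$. The group $H$ acts on the hyperbolic plane, the stabilizer
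of a point $o$ is compact, and $\norm h\asymp e^{\dist(o,ho)}$. A disc of radius
$\log L+O(1)$ is covered by $O(L)$ unit discs. Hence all our $\gamma$ lie in
$O(L)$ left translates of a fixed bounded subset of $G$, and each translate
contains $O(1)$ elements of $\Gamma$.
\end{proof}

Let $\cP\simeq\R^5$ be the space of real polynomials of degree at most $4$, with
the maximum norm on coefficients. Lagrange interpolation gives
\begin{equation}\label{eq: sublevel}
\bigl|\{r\in[0,1]:|p(r)|\leq b\norm p\}\bigr|\ll b^{1/4}
\qquad(0\neq p\in\cP,\ b>0).
\end{equation}
The curve $\xi(x)=u_{-x}e_3=(x^2/2,-x,1)$ lies on the cone $Q_0=0$. For
$q\in\cK$, define a linear map $\pi_q:\cS\to\cP$ by
\[
(\pi_qw)(x)=w\bigl(g_q^{-1}\xi(x)\bigr).
\]
The polynomial $w(\xi(x))$ vanishes identically only when $w\in\R Q_0$.
Therefore
\begin{equation}\label{eq: kernel}
\norm{\pi_qw}\asymp\dist(w,\R q).
\end{equation}

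The next lemma contains all the dynamics we need.

\begin{lemma}\label{lem: reduction}
There is a small constant $c_0>0$ with the following property. For $q\in\cK$ and
$0<\delta\leq c_0$, there are a set $E\subset[0,1]$ with $|E|\geq3/4$ and a
measurable family
\begin{equation}\label{eq: gamma r}
\gamma_r=g_q^{-1}u_{-r}d_\delta\,\omega_r\in\Gamma,\qquad
\omega_r\in\Omega,\quad r\in E,
\end{equation}
so that the following hold.
\begin{enumerate}
\item[(a)] $\norm{\gamma_r^{\pm1}}\ll\delta^{-1}$, and $q'\circ\gamma_r\in\cK$
for all $q'\in\cQ\cap B(q,c_0\delta^2)$.
\item[(b)] Each value of $r\mapsto\gamma_r$ is taken on a set of measure
$O(\delta)$.
\item[(c)] $|(\pi_qw)^{(i)}(r)|\ll\delta^{2-i}\norm{w\circ\gamma_r}$ for all
$w\in\cS$ and $0\leq i\leq4$.
\item[(d)] $\norm{\pi_q(q'-q'')}\gg\norm{q'-q''}$ for all
$q',q''\in\cQ\cap B(q,c_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first coordinate of $d_\delta^{-1}u_rv$ is $\delta^{-1}(v_1+rv_2+r^2v_3/2)$.
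Thus $\max_{r\in[0,1]}\norm{d_\delta^{-1}u_rv}\gg\delta^{-1}\norm v$. The same
holds in $\bigwedge^2\R^3$, which is isomorphic to $\R^3$ as a representation of
$H$. If $c_0$ is small, Theorem~\ref{thm: KM} therefore applies to
$d_\delta^{-1}u_rg_q$ and gives~\eqref{eq: gamma r}.

Part~(a) follows, because $q\circ\gamma_r=Q_0\circ\omega_r$ has norm at most
$C_0-1$. If $\gamma_r=\gamma_{r'}$, then
$u_{(r-r')/\delta}=\omega_r\omega_{r'}^{-1}$ is bounded, which proves~(b). Since
$u_{-r}d_\delta\,\xi(x)=\delta^{-1}\xi(r+\delta x)$, we have
\[
(w\circ\gamma_r)\bigl(\omega_r^{-1}\xi(x)\bigr)=\delta^{-2}(\pi_qw)(r+\delta x),
\]
and~(c) follows by comparing coefficients. For~(d), let $w=q'-q''$. Then
\[
0=\det q'-\det q''=\tr(q^{-1}w)+O(c_0\norm w).
\]
As $\tr(q^{-1}q)=3$, this gives $\dist(w,\R q)\gg\norm w$ when $c_0$ is small.
Now apply~\eqref{eq: kernel}.
\end{proof}

Finally, fix $\vare=10^{-7}$. For $\beta>0$ and $0<\Delta<1$, we say that
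$\Dim(\beta,\Delta)$ \emph{holds} if there is a probability measure $\mu$ on
$\cF(\Delta T)$ with
\begin{equation}\label{eq: dim}
\mu(B(w,\rho))\leq\Delta^{-\vare}\rho^\beta
\qquad\text{for all $w\in\cS$ and all $\rho\geq\Delta$.}
\end{equation}

\section{A projection theorem}\label{sec: projection}

All implied constants in this section are absolute. Let $\sB$ be the unit ball
of $\cP$, and fix $0<\delta<1$. For $r\in[0,1]$ and $\bs=(s_0,\ldots,s_4)$,
define the box
\[
\Pi_r(\bs)=\{p\in\cP:|p^{(i)}(r)|\leq\delta^{s_i}\text{ for }0\leq i\leq4\}.
\]

\begin{thm}\label{thm: projection}
Let $0<\beta<5$ and $K>0$. Let $\mu$ be a finitely supported probability measure
on $\cP$ so that
\[
\mu(f+b\sB)\leq Kb^\beta\qquad\text{for all $f\in\cP$ and $\delta^4\leq b\leq1$.}
\]
Then for all $t\geq1$, the set of $(f,r)\in\cP\times[0,1]$ with
\[
\mu\bigl(f+\Pi_r(4,3,2,1,0)\bigr)>tK\delta^{2\beta+\beta(5-\beta)/50}
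\]
has $\mu\times\Leb$ measure $O(t^{-c})$, where $c>0$ is absolute.
\end{thm}

The box has the volume of a ball of radius $\delta^2$, and such a ball has mass
at most $K\delta^{2\beta}$. The theorem says that a typical box does better by a
power of $\delta$.

\subsection*{Inequalities which hold with high probability}
Let $f$ be a random polynomial with law $\mu$. Let $r,r',\ldots$ be uniform in
$[0,1]$, independent of each other and of $f$; we call these the
\emph{parameters}. For nonnegative random variables, write $X\lesssim Y$ if
\[
\mathbb P(X>tY)\leq Ct^{-c}\qquad\text{for all $t\geq1$,}
\]
with absolute $C,c>0$. A bounded number of such inequalities may be chained,
added, or multiplied. By Markov's inequality, $\mathbb E(X/Y)\ll1$ implies
$X\lesssim Y$. Moreover, if $Y$ depends only on $f$, and $X_1,\ldots,X_n$, with
$n\leq5$, are independent and identically distributed given $f$, then
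\begin{equation}\label{eq: copies}
X_1\cdots X_n\lesssim Y^n\quad\text{implies}\quad X_1\lesssim Y.
\end{equation}
Indeed, Jensen's inequality gives
$\mathbb P(X_1>tY)^n\leq\mathbb P(X_i>tY\text{ for all }i)$.

For a symmetric convex body $A\subset\cP$, which may depend on the parameters,
put
\[
[A]=\mu(f+A).
\]
This is a positive random variable. The next lemma is a pointwise form of the
submodularity of entropy; compare~\cite{BH24}.

\begin{lemma}\label{lem: submodular}
Let $A_1$ and $A_2$ be two such bodies.
\begin{enumerate}
\item[(a)] If $A_1\subset LA_2$, where $L\geq1$ depends only on the parameters
and $L\lesssim1$, then $[A_1]\lesssim[A_2]$.
\item[(b)] $[A_1]\,[A_2]\lesssim[A_1\cap A_2]\,[A_1+A_2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the parameters. Note first that
\begin{equation}\label{eq: basic}
\int_D\frac{\diff\mu(f)}{\mu(f+A)}\leq1\qquad\text{whenever $D-D\subset A$.}
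\end{equation}
Any translate of $LA_2$ is covered by $O(L^5)$ translates of $\frac12A_2$. Hence
\[
\int\frac{[A_1]}{[A_2]}\diff\mu(f)
\leq\int\!\!\int_{f_1+LA_2}\frac{\diff\mu(f)}{\mu(f+A_2)}\diff\mu(f_1)\ll L^5,
\]
which proves~(a).

For~(b), write $I=A_1\cap A_2$ and $S=A_1+A_2$. Given $f_1,f_2\in\cP$, let
$D=(f_1+A_1)\cap(f_2+A_2)$. Then $D-D\subset2I$, and $f+2S\supset f_1+S$ for all
$f\in D$. Also, $D$ is empty unless $f_2\in f_1+S$. Thus~\eqref{eq: basic} gives
\begin{align*}
\int\frac{[A_1][A_2]}{[2I][2S]}\diff\mu(f)
&=\iint\!\int_D\frac{\diff\mu(f)}{\mu(f+2I)\,\mu(f+2S)}\diff\mu(f_2)\diff\mu(f_1)\\
&\leq\int\!\!\int_{f_1+S}\frac{\diff\mu(f_2)}{\mu(f_1+S)}\diff\mu(f_1)=1.
\end{align*}
Part~(a) removes the factors $2$.
\end{proof}

\subsection*{No loss of dimension}
The next two lemmas hold for any $\mu$. They are instances of the subcritical
estimates of~\cite{BH24,BH25,Lin}, and the use of sums and intersections of
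subspaces in this context comes from~\cite{BHZ,Lin}. In our case there is a
short direct proof.

Given $0<b\leq a$, define for each subspace $V\subset\cP$
\[
F(V)=\frac{[(V\cap a\sB)+b\sB]}{[a\sB]}.
\]
Then $F(\cP)\lesssim1$, and $\tau:=F(0)=[b\sB]/[a\sB]$ depends only on $f$. Let
$V_k(r)\subset\cP$ be the space of polynomials divisible by $(x-r)^k$.

\begin{lemma}\label{lem: subspaces}
For $1\leq k\leq4$ we have $F(V_k(r))\lesssim\tau^{k/5}$.
\end{lemma}

\begin{proof}
By a \emph{polynomial basis} we mean five elements of $\cP$ which are fixed
polynomial functions of the parameters, and whose determinant $J$ is not
identically zero. Applying~\eqref{eq: sublevel}, or its analogue in higher
degree, one variable at a time, we get $|J|^{-1}\lesssim1$. So the matrix of the
basis and its inverse both have norm $\lesssim1$.

Suppose $V$ is spanned by a subset of a polynomial basis. Up to dilation by a
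factor $\lesssim1$, the body $(V\cap a\sB)+b\sB$ is then the box with sides $a$
along this subset and $b$ along the other basis vectors. Therefore
Lemma~\ref{lem: submodular} gives
\begin{equation}\label{eq: F}
F(V)F(V')\lesssim F(V\cap V')F(V+V')
\end{equation}
whenever $V$ and $V'$ are spanned by subsets of the same polynomial basis.

We use the pairing
$\langle p,\tilde p\rangle=\sum_{j=0}^4(-1)^jp^{(j)}(x)\tilde p^{(4-j)}(x)$ on
$\cP$. Differentiation shows that it does not depend on $x$. Taking $x=r$, we
see that it is nondegenerate and that $V_k(r)^\perp=V_{5-k}(r)$.

Let $v$ be either $(x-r)^4$ or $(x-r)^2(x-r')^2$. In both cases the values of
$v$ span $\cP$, so five independent copies $v_1,\ldots,v_5$ form a polynomial
basis. The dual basis, multiplied by the determinant, is also a polynomial
basis, and each $v_i^\perp$ is spanned by four of its members. We
apply~\eqref{eq: F} four times, adding the lines $\R v_i$ one at a time, and
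likewise intersecting the hyperplanes $v_i^\perp$ one at a time. This gives
\[
\prod_{i=1}^5F(\R v_i)\lesssim\tau^4\qquad\text{and}\qquad
\prod_{i=1}^5F(v_i^\perp)\lesssim\tau.
\]
By~\eqref{eq: copies}, we conclude that
\begin{equation}\label{eq: lines}
F(\R v)\lesssim\tau^{4/5}\qquad\text{and}\qquad F(v^\perp)\lesssim\tau^{1/5}.
\end{equation}
For $v=(x-r)^4$, these are the cases $k=4$ and $k=1$.

Now let $v=(x-r)^2(x-r')^2$. Each of $V_k(r)$ and $V_k(r')$ is spanned by a
subset of the polynomial basis $(x-r)^j(x-r')^{4-j}$, $0\leq j\leq4$. For
$r\neq r'$, we have
\[
V_2(r)\cap V_2(r')=\R v,\qquad V_2(r)+V_2(r')=\cP.
\]
Taking orthogonal complements, $V_3(r)+V_3(r')=v^\perp$ and
$V_3(r)\cap V_3(r')=0$. Hence~\eqref{eq: F} and~\eqref{eq: lines} imply
\[
F(V_2(r))F(V_2(r'))\lesssim\tau^{4/5}\qquad\text{and}\qquad
F(V_3(r))F(V_3(r'))\lesssim\tau^{6/5}.
\]
The cases $k=2$ and $k=3$ follow from~\eqref{eq: copies}.
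\end{proof}

Write $m(s)=[\delta^s\sB]$, and abbreviate $[\Pi_r(\bs)]$ to $[\bs]$. The box
$\Pi_r(s,\ldots,s)$ is comparable to $\delta^s\sB$. Thus
Lemma~\ref{lem: submodular} gives
\begin{equation}\label{eq: cut}
[\bs]\,m(s)\lesssim[\max(\bs,s)]\,[\min(\bs,s)],
\end{equation}
where the maximum and minimum are taken in each coordinate.

\begin{lemma}\label{lem: no loss}
If $s_0\geq s_1\geq\cdots\geq s_4$, then
$[\bs]\lesssim\prod_{i=0}^4m(s_i)^{1/5}$.
\end{lemma}

\begin{proof}
Let $\bs^k=\min(\bs,s_k)$. Then $\bs^0=\bs$ and $[\bs^4]\lesssim m(s_4)$. For
$1\leq k\leq4$, the first $k$ entries of $\max(\bs^{k-1},s_k)$ equal $s_{k-1}$,
and the others equal $s_k$. The corresponding box is comparable to
$(V_k(r)\cap a\sB)+b\sB$ with $a=\delta^{s_k}$ and $b=\delta^{s_{k-1}}$. By
\eqref{eq: cut} and Lemma~\ref{lem: subspaces},
\[
[\bs^{k-1}]\lesssim\Bigl(\frac{m(s_{k-1})}{m(s_k)}\Bigr)^{k/5}[\bs^k].
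\]
Chaining these four inequalities proves the lemma.
\end{proof}

\subsection*{The gain}
\begin{proof}[Proof of Theorem~\ref{thm: projection}]
Put $\alpha=\beta/5$ and $\sigma=(1-\alpha)/2$. By~\eqref{eq: cut} with $s=3$,
\begin{equation}\label{eq: cut at 3}
[4,3,2,1,0]\;m(3)\lesssim[4,3,3,3,3]\;[3,3,2,1,0].
\end{equation}
We split $\Pi_r(4,3,3,3,3)$ into two parts according to the size of $p'(r)$. The
part where $|p'(r)|\leq\delta^{3+\sigma}$ is the box $\Pi_r(4,3+\sigma,3,3,3)$.
The other part is contained in $C\delta^3\sB$ for an absolute $C$, and
by~\eqref{eq: transversal} a given $p$ belongs to it with probability at most
$8\delta^{1-\sigma}$. The mass of its translate by $f$, averaged over $r$, is
thus at most $8\delta^{1-\sigma}[C\delta^3\sB]$. Therefore
\[
[4,3,3,3,3]\lesssim[4,3+\sigma,3,3,3]+\delta^{1-\sigma}m(3).
\]
Insert this in~\eqref{eq: cut at 3}, and apply Lemma~\ref{lem: no loss} to the
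two boxes which remain on the right. We get
\begin{multline*}
[4,3,2,1,0]\lesssim\\
\bigl(m(0)m(1)m(2)\bigr)^{1/5}
\Bigl(\bigl(m(3+\sigma)m(4)\bigr)^{1/5}+\delta^{1-\sigma}m(3)^{2/5}\Bigr).
\end{multline*}
By hypothesis, $m(s)^{1/5}\leq K^{1/5}\delta^{\alpha s}$ for $0\leq s\leq4$. So
the right side is at most
\[
K\bigl(\delta^{10\alpha+\alpha\sigma}+\delta^{9\alpha+1-\sigma}\bigr)
=K\delta^{2\beta}\bigl(\delta^{\alpha\sigma}+\delta^{\sigma}\bigr).
\]
Since $\sigma\geq\alpha\sigma=\beta(5-\beta)/50$, the theorem follows.
\end{proof}

\section{Initial dimension}\label{sec: initial}

Put $M=R^{1/40}$. In this section we prove the following.

\begin{propos}\label{prop: initial}
If part~(2) of Theorem~\ref{thm: main} fails, then $\Dim(10^{-4},M^{-1})$ holds.
\end{propos}

Let $E$ and $\gamma_r$ be given by Lemma~\ref{lem: reduction} with $q=Q$ and
$\delta=M^{-1}$. Put $Q_r=Q\circ\gamma_r\in\cK$. For a measurable set
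$J\subset E$, let $d(J)$ be the diameter of $\{Q_r:r\in J\}$, and let
\[
W(J)=\{w\in\cS:\text{$w\circ\gamma_r$ is the same for all $r\in J$}\}.
\]

\subsection*{A closing lemma}
As in~\cite{EMV,LM14,LM23}, we turn many near returns into a system of linear
equations with integer coefficients.

\begin{lemma}\label{lem: closing}
Suppose $|J|\geq M^{-1/20}$ and $d(J)\leq M^{-11}$. Then $W(J)=\R Q'$ for an
integral form $Q'$ with $0<\norm{Q'}\ll M^{10}$, and
\[
M^{-2}d(J)\ll\dist(Q,\R Q')\ll M^{10}d(J).
\]
\end{lemma}

\begin{proof}
Fix $r_0\in J$. We first show that $\dim W(J)\leq1$. If not, there is some
$w\in W(J)$ with $\norm w=1$ and $\tr(wQ)=0$. By~\eqref{eq: kernel}, the
polynomial $p=\pi_Qw$ has $\norm p\gg1$. For $r\in J$, the element
$\sigma_r=\gamma_r\gamma_{r_0}^{-1}$ satisfies
\[
w\circ\sigma_r=w\qquad\text{and}\qquad
\norm{Q\circ\sigma_r-Q}\ll M^2d(J)\leq M^{-9}.
\]
Let $L=M^{4/5}$. By Lemmas~\ref{lem: count} and~\ref{lem: reduction}(b), the set
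of $r\in J$ with $\norm{\sigma_r}\leq L$ has measure $O(L/M)$.

For any other $r\in J$, choose a unit vector $v$ with $\norm{\sigma_rv}>L$, and
put
\[
z=u_rg_Q\sigma_rv=d_{1/M}\,\omega_r\gamma_{r_0}^{-1}v.
\]
The first expression shows that $\norm z\gg L$ and $Q_0(z)=Q(\sigma_rv)=O(1)$.
The second shows that $z_1=O(1)$. Hence $z_2^2\ll1+|z_3|$. It follows that
$|z_3|\gg L$ and $z/z_3=e_3+O(L^{-1/2})$. Since $w(\sigma_rv)=w(v)=O(1)$,
\[
p(r)=w(g_Q^{-1}u_{-r}e_3)=z_3^{-2}\,w(\sigma_rv)+O(L^{-1/2})=O(L^{-1/2}).
\]
By~\eqref{eq: sublevel}, these $r$ form a set of measure $O(L^{-1/8})$.
Altogether $|J|\ll M^{-1/10}$, a contradiction.

The entries of $w\circ\gamma_r-w\circ\gamma_{r_0}$, for $r\in J$, are linear
functionals of the six entries of $w$, with integer coefficients of size
$O(M^2)$. Their common kernel is $W(J)$, and their values at $Q$ are at most
$d(J)$ in absolute value. If six of them were independent, Cramer's rule would
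give $1\leq\norm Q\ll M^{10}d(J)\leq M^{-1}$. So their span has dimension exactly
five. The $5\times5$ minors of five independent ones give $Q'$.

Complete these five to a basis of $\cS^*$ using a coordinate functional $\phi$,
and choose $t\in\R$ with $\phi(Q-tQ')=0$. Cramer's rule now gives
$\norm{Q-tQ'}\ll M^{10}d(J)$. The remaining inequality holds because
$Q_r-Q_{r_0}$ does not change when $Q$ is replaced by any element of $Q+\R Q'$.
\end{proof}

\begin{lemma}\label{lem: spread}
If part~(2) of Theorem~\ref{thm: main} fails, then there are a number
$\varrho\in[M^{29}T^{-2},c_0^3]$ and a probability measure $\nu$ on
$\{Q_r:r\in E\}$, whose support has diameter at most $\varrho$, so that
\[
\nu\bigl(B(w,M^{-13}\varrho)\bigr)\ll M^{-1/40}\qquad\text{for all $w\in\cS$.}
\]
\end{lemma}

\begin{proof}
We take $\nu$ to be the image under $r\mapsto Q_r$ of the normalized Lebesgue
measure on a suitable set $J_0\subset E$.

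Suppose first that $d(J)>M^{-11}$ whenever $|J|\geq M^{-1/40}$. Let
$\varrho=c_0^3$; this is in the required range since $T\geq M^{40}$. As $\cK$ is
bounded, there is a set $J_0$ with $|J_0|\gg1$ and $d(J_0)\leq\varrho$, and it
has the desired property.

Otherwise, there is a set $J_0$ with $|J_0|\geq M^{-1/40}$ and
$\varrho:=d(J_0)\leq M^{-11}$. Let $Q'$ be given by Lemma~\ref{lem: closing}, and
write
\[
\eta=\dist(Q,\R Q')=\norm{Q-tQ'}\ll M^{10}\varrho\leq M^{-1}.
\]
Then $t^3\det Q'=1+O(\eta)$. So $Q'$ is nondegenerate, and
$\norm{Q-\lambda Q'}\ll\eta$ for $\lambda=(\det Q')^{-1/3}$. Since
$\norm{Q'}\leq R$ and part~(2) fails, we get $\eta\gg M^{40}T^{-2}$. Hence
$\varrho\geq M^{29}T^{-2}$.

Now let $J\subset J_0$ have measure at least $M^{-1/20}$. Lemma~\ref{lem: closing}
applies to $J$ as well, and it gives the same line because
$W(J)\supset W(J_0)$. Therefore
\[
d(J)\gg M^{-10}\eta\gg M^{-12}\varrho.
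\]
Thus a ball of radius $M^{-13}\varrho$ has $\nu$-measure at most
$M^{-1/20}/|J_0|\leq M^{-1/40}$.
\end{proof}

\subsection*{From one scale to all scales}
We pass to a ball in which $\nu$ is densest, as in~\cite{BFLM,LM23}, and expand
it to unit size.

\begin{proof}[Proof of Proposition~\ref{prop: initial}]
Let $\nu$ and $\varrho$ be as in Lemma~\ref{lem: spread}, and let
$\alpha=10^{-3}$. Among the balls $D=B(q,\rho)$ with $q\in\supp\nu$ and
$M^{-13}\varrho\leq\rho\leq\varrho$, choose one which maximizes
$\nu(D)\rho^{-\alpha}$. Comparing with a ball of radius $\varrho$, we see that
$\nu(D)\geq M^{-13\alpha}$. Let $\nu_D$ be the normalized restriction of $\nu$ to
$D$. Then
\begin{equation}\label{eq: densest}
\nu_D(B(q',b\rho))\ll b^\alpha\qquad
\text{for $q'\in\supp\nu_D$ and $M^{-1}\leq b\leq1$.}
\end{equation}
If $b\rho\geq M^{-13}\varrho$, this follows from maximality. If not, the left
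side is $O(M^{-1/40+13\alpha})$ by Lemma~\ref{lem: spread}, and
$M^{-1/40+13\alpha}\leq M^{-\alpha}\leq b^\alpha$.

Apply Lemma~\ref{lem: reduction} to $q$ with $\delta=(\rho/c_0)^{1/2}\leq c_0$,
and call the result $E'$ and $\gamma'_r$. Since $\rho\geq M^{16}T^{-2}$, we have
$\norm{\gamma'_r}\ll TM^{-8}$. By part~(a) of that lemma, the image $\mu_r$ of
$\nu_D$ under $q'\mapsto q'\circ\gamma'_r$ is supported on $\cF(T/M)$. For
$M^{-1}\leq b\leq1$, let
\[
I_r(b)=(\nu_D\times\nu_D)
\bigl\{(q',q''):\norm{(q'-q'')\circ\gamma'_r}\leq2b\bigr\},
\]
so that $\mu_r(B(w,b))^2\leq I_r(b)$ for every $w$.

The pairs with $\norm{q'-q''}\leq b^{1/2}\rho$ have measure $O(b^{\alpha/2})$
by~\eqref{eq: densest}. For any other pair, $p=\pi_q(q'-q'')$ has
$\norm p\gg b^{1/2}\rho$ by Lemma~\ref{lem: reduction}(d). If this pair is
counted in $I_r(b)$, then Lemma~\ref{lem: reduction}(c) gives
$|p(r)|\ll b\delta^2\ll b^{1/2}\norm p$. By~\eqref{eq: sublevel}, this happens
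for a set of $r$ of measure $O(b^{1/8})$. Thus
\[
\int_{E'}I_r(b)\diff r\ll b^{\alpha/2}.
\]
Divide by $b^{\alpha/2}$ and sum over the dyadic $b\in[M^{-1},1]$. We find some
$r\in E'$ with $I_r(b)\ll b^{\alpha/2}\log M$ for all these $b$. For this $r$,
\[
\mu_r(B(w,b))\ll b^{\alpha/4}\log M\qquad(w\in\cS,\ b\geq M^{-1}).
\]
Since $\alpha/4>10^{-4}$ and $M$ is large, this implies~\eqref{eq: dim} with
$\beta=10^{-4}$ and $\Delta=M^{-1}$.
\end{proof}

\section{Improving the dimension}\label{sec: improve}

\begin{propos}\label{prop: improve}
Let $10^{-4}\leq\beta\leq4.8$, and let $\Delta$ be small enough. Then
$\Dim(\beta,\Delta)$ implies $\Dim(\beta+\vare^2/10,\ \Delta^{1-\vare/15})$.
\end{propos}

\begin{proof}
Let $\mu$ be a probability measure on $\cF(\Delta T)$ satisfying~\eqref{eq: dim}.
Put
\[
\delta=\Delta^{\vare/30}\qquad\text{and}\qquad
\Delta'=\Delta\delta^{-2}=\Delta^{1-\vare/15}.
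\]
Partition $\cS$ into cubes of side $\delta^3$. For every cube which meets
$\supp\mu$, let $P$ denote the intersection and choose $q_P\in P$. Let $E_P$ and
$\gamma_{P,r}$ be given by Lemma~\ref{lem: reduction} for $q_P$ and $\delta$. By
part~(a) of that lemma,
\[
q\circ\gamma_{P,r}\in\cF(\Delta'T)\qquad\text{for all $q\in P$ and $r\in E_P$.}
\]

Call a pair $(q,r)$, with $q\in P$, \emph{good} if $r\in E_P$ and
\begin{equation}\label{eq: good}
\mu\bigl\{q'\in P:\norm{(q'-q)\circ\gamma_{P,r}}\leq2\rho\bigr\}
\leq\delta^{10\vare}\Delta^{-\vare}\rho^\beta
\end{equation}
for every dyadic $\rho\in[\Delta',2\delta^5]$. We claim that the good pairs have
$\mu\times\Leb$ measure at least $1/2$.

To see this, fix $P$ and $\rho$. Let $\phi=(C\rho\delta^{-2})^{-1}\pi_{q_P}$,
where $C$ is a large constant. By Lemma~\ref{lem: reduction}(c), $\phi$ maps the
set in~\eqref{eq: good} into $\phi(q)+\Pi_r(4,3,2,1,0)$. For $b\geq\delta^4$ we
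have $b\rho\delta^{-2}\geq\Delta$. So Lemma~\ref{lem: reduction}(d)
and~\eqref{eq: dim} imply
\[
\mu\{q'\in P:\phi(q')\in f+b\sB\}\ll\Delta^{-\vare}(\rho\delta^{-2})^\beta b^\beta
\qquad(f\in\cP,\ b\geq\delta^4).
\]
Apply Theorem~\ref{thm: projection} to the image of $\mu|_P/\mu(P)$ under $\phi$,
with $t=\delta^{-\vare}$. The factor $\delta^{2\beta}$ in that theorem cancels
the factor $\delta^{-2\beta}$ above, and $\beta(5-\beta)/50\geq20\vare$. Hence
the pairs in $P\times E_P$ for which~\eqref{eq: good} fails have measure
$O(\delta^{c\vare}\mu(P))$. There are $O(|\log\Delta|)$ values of $\rho$, and
$|E_P|\geq3/4$, so the claim follows.

Restrict $\mu\times\Leb$ to the good pairs, normalize, and let $\mu'$ be the
image under $(q,r)\mapsto q\circ\gamma_{P,r}$. Let $D$ be a ball of dyadic radius
$\rho\in[\Delta',2\delta^5]$ which contains a point $q^*\in\supp\mu'$. For fixed
$P$ and $r$, consider the $q\in P$ for which $(q,r)$ is good and
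$q\circ\gamma_{P,r}\in D$. Applying~\eqref{eq: good} to any one of them bounds
their total mass. Thus
\begin{equation}\label{eq: overlap}
\mu'(D)\leq2\delta^{10\vare}\Delta^{-\vare}\rho^\beta
\sum_P\bigl|\{r\in E_P:\text{$P\circ\gamma_{P,r}$ meets $D$}\}\bigr|.
\end{equation}

The sum in~\eqref{eq: overlap} is $O(1)$. Indeed, suppose $\gamma=\gamma_{P,r}$
and $P\circ\gamma$ meets $D$. Then $\norm{\gamma^{-1}}\ll\delta^{-1}$, and
$q^*\circ\gamma^{-1}$ is within $O(\rho\delta^{-2})=O(\delta^3)$ of $P$. By
Lemma~\ref{lem: count}, there are $O(\delta^{-1})$ possibilities for $\gamma$.
Each of them leaves $O(1)$ possibilities for $P$. By
Lemma~\ref{lem: reduction}(b), each pair $(P,\gamma)$ contributes $O(\delta)$ to
the sum.

We conclude that
\[
\mu'(B(w,\rho))\leq\delta^{5\vare}\Delta^{-\vare}\rho^\beta
\]
for all $w$ and all $\rho\in[\Delta',\delta^5]$. The same bound holds for
$\rho\geq\delta^5$, where the right side exceeds $1$ because
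$\Delta^{-\vare}=\delta^{-30}$. Finally, for $\rho\geq\Delta'$,
\[
\delta^{5\vare}\Delta^{-\vare}=(\Delta')^{-\vare}\Delta^{\vare^2/10}
\leq(\Delta')^{-\vare}\rho^{\vare^2/10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: many forms}]
Let $n$ be the least integer with $10^{-4}+n\vare^2/10>4.8$, and put
\[
\theta=\tfrac1{40}(1-\vare/15)^n,\qquad\rho=R^{-\theta}.
\]
Start from Proposition~\ref{prop: initial} and apply
Proposition~\ref{prop: improve} $n$ times. This is legitimate for large $R$,
since all the scales involved are at most $\rho$. We obtain a probability
measure on $\cF(\rho T)$ which gives every ball of radius $\rho$ mass at most
$\rho^{4.8-\vare}\leq\rho^{19/4}$. A maximal subset of $\cF(\rho T)$ whose points
are pairwise more than $\rho$ apart therefore has at least $\rho^{-19/4}$
elements.
\end{proof}

\section{From large dimension to values of \texorpdfstring{$Q$}{Q}}\label{sec: values}

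Rogers' formula shows that most lattices meet a given large set; this use of it
is familiar from~\cite{AM}. The forms in Theorem~\ref{thm: many forms} are too
numerous to be all exceptional.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Assume that part~(2) fails. Let $\rho=R^{-\theta}$, and let $\mathcal E$ be the
set of forms given by Theorem~\ref{thm: many forms}. Put $N=\rho^{-2/5}$ and
$\eta=\rho^{1/10}$. Given $s$ with $|s|\leq N$, let
\[
A=\{y\in\R^3:\norm y\leq N,\ |Q_0(y)-s|\leq\eta\}.
\]
For $|y_2|\leq N/4$ and $N/4\leq y_3\leq N/2$, the $y_1$ with $y\in A$ form an
interval of length $\eta/y_3$. Hence $|A|\gg\eta N=\rho^{-3/10}$.

For $q\in\mathcal E$, let
\[
Z_q=\{g\in G:\norm{gg_q^{-1}}\leq2,\ \norm{Q_0\circ g-q}\leq\rho/2\}.
\]
These sets are disjoint. Each contains a neighborhood of width $\gg\rho$ of a
piece of $Hg_q$ of size $\gg1$. As $H$ has codimension $5$ in $G$, each has Haar
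measure $\gg\rho^5$. Their union is bounded, so its image in $G/\Gamma$ has
measure $\gg\rho^{5-19/4}=\rho^{1/4}$. For large $R$ this exceeds
$2\zeta(3)/|A|\ll\rho^{3/10}$.

By Theorem~\ref{thm: Rogers}, there are $q\in\mathcal E$, $g\in Z_q$, and a
primitive $v\in\Z^3$ with $gv\in A$. Then $\norm v\ll N$ and
\[
|q(v)-s|\leq\eta+O(\rho N^2)\leq2\eta.
\]
Write $q=Q\circ\gamma$ with $\gamma\in\Gamma$ and $\norm\gamma\leq\rho T$. The
vector $\gamma v$ is primitive, and
\[
\norm{\gamma v}\ll\rho^{3/5}T,\qquad|Q(\gamma v)-s|\leq2R^{-\theta/10}.
\]
Thus, for large $R$, part~(1) holds with $\kappa=\theta/11$.
\end{proof}

\end{document}
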